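\documentclass[a4paper,12pt]{article}
\usepackage[text={6.5in,8.4in},centering]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\dot{W}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\title{\bf Pathwise uniqueness and non-uniqueness for non-negative solutions of the stochastic heat equation with rough initial conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
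\maketitle

\begin{center}
\begin{minipage}{5in}
\footnotesize\textbf{Abstract:}
We consider non-negative solutions of $\partial_tu=-(-\Delta)^{\alpha/2}u+u^\gamma\W$ on the real line, where $\W$ is space-time white noise, $1<\alpha\le2$, $\frac12\le\gamma<1$, and the initial condition is a non-zero finite measure. For $\alpha<2$, we prove that pathwise uniqueness holds if and only if $\gamma\ge\frac{\alpha+1}{2\alpha}$. In particular, it fails for the Konno--Shiga equation for the density of the $\alpha$-stable superprocess, for every $\alpha\in\;]1,2[$. For the Laplacian, the threshold is not the limiting value $\frac34$: there is $\gamma_0<\frac34$ such that non-negative solutions are pathwise unique for all $\gamma>\gamma_0$, although uniqueness is known to fail among signed solutions for every $\gamma<\frac34$.
\end{minipage}
\end{center}

\section{Introduction}

Since the late 1980s, a basic question about the stochastic heat equation
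\begin{align}\label{E:Heat}
\begin{cases}
\left(\frac{\partial}{\partial t}-L\right)u(t,x)=u(t,x)^\gamma\,\W(t,x),& x\in\R,\ t\in\R_+^*,\\
\quad u\ge0,\qquad u(0,\cdot)=\mu(\cdot),
\end{cases}
\end{align}
has been whether the noise determines the solution. Here $\W$ is a space-time white noise, $\R_+^*=\;]0,\infty[$, $\gamma\in[\frac12,1[$, and $L=-(-\Delta)^{\alpha/2}$ with $\alpha\in\;]1,2]$. The initial data $\mu$ belongs to the set $\calM_F(\R)$ of finite non-negative Borel measures. One says that {\it pathwise uniqueness} holds if any two solutions on the same filtered probability space, with the same noise and with initial data $\mu$, coincide almost surely.

The question comes from branching processes. For $\gamma=\frac12$, Konno and Shiga \cite{KS} showed that \eqref{E:Heat} is satisfied by the density of the superprocess with binary branching whose particles move as symmetric $\alpha$-stable processes. The case $\alpha=2$ is super-Brownian motion (see also \cite{Reimers}). These solutions are unique in law, and Mytnik \cite{Mytnik} extended uniqueness in law to $\alpha=2$ and $\gamma\in\;]\frac12,1[$. To our knowledge, pathwise uniqueness for $\gamma=\frac12$ has not been decided for any value of $\alpha$.

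When $u^\gamma$ is replaced by a Lipschitz function of $u$, pathwise uniqueness is classical \cite{Walsh}. Chen and Dalang developed this case for measure-valued initial data: see \cite{CD1,CD2} for existence, uniqueness and moments, and \cite{CD3} for H\"older continuity. For $\alpha=2$ and coefficients that are only $\gamma$-H\"older continuous, Mytnik and Perkins \cite{MP} proved pathwise uniqueness for $\gamma>\frac34$, by showing that the difference of two solutions is more regular near its zeros than the usual H\"older exponents indicate. The endpoint $\gamma=\frac34$ was reached very recently by Li, Xiong and Yang \cite{LXY}. These results are sharp among signed solutions: Mueller, Mytnik and Perkins \cite{MMP1} proved that uniqueness fails for the coefficient $|u|^\gamma$ when $\gamma<\frac34$. For non-degenerate coefficients, uniqueness in law below $\frac34$ has been obtained by Han \cite{Han}.

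The solutions of \cite{MMP1} take both signs, so they give no information on \eqref{E:Heat}. The known non-negative counterexamples with a power coefficient use an additional immigration term on the right-hand side. They are due to Burdzy, Mueller and Perkins \cite{BMP} for $\gamma<\frac12$, and to Y.-T.~Chen \cite{YTChen} for $\gamma=\frac12$. We know of no earlier result, in either direction, for \eqref{E:Heat} itself with $\gamma<\frac34$.

Our aim is to treat this equation. Set
\begin{equation}\label{E:a}
\gamma_c(\alpha):=\frac{\alpha+1}{2\alpha},\qquad a:=\frac{\alpha-1}{2-2\gamma},
\end{equation}
so that $\gamma\ge\gamma_c(\alpha)$ if and only if $a\ge\alpha$. For $\alpha<2$, we give a complete answer: if $\mu\neq0$, then pathwise uniqueness holds exactly when $\gamma\ge\gamma_c(\alpha)$ (Theorem \ref{T:Stable}). It therefore fails for all the stable superprocesses of Konno and Shiga other than super-Brownian motion. Since $\gamma_c(2)=\frac34$, one might expect the same dichotomy for the Laplacian. This is false: for $\alpha=2$, pathwise uniqueness persists on an interval of exponents below $\frac34$ (Theorem \ref{T:Laplace}). We do not compute the length of this interval, and the case of super-Brownian motion remains open.

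The uniqueness statements rest on one inequality. We regularize the mass of the positive part of the difference of two solutions by means of an obstacle problem. The resulting error is of order $\theta^{1-\alpha/a}$ times the probability that a solution is of order $\theta$, where $\theta\downarrow0$. For $\alpha=2$, we show that this probability is bounded by a power of $\theta$, with an exponent that does not degenerate as $\gamma\uparrow\frac34$. That the size of the boundary of the zero set should matter for pathwise uniqueness is an idea that motivates \cite{MMP2}, where the exact exponent is found for super-Brownian motion.

For $\alpha<2$, the jumps of the underlying motion carry mass to places where the solution vanishes, and so they act as an immigration term that is internal to the equation. As in \cite{BMP,MMP1,YTChen}, we collect incoming mass into small atoms and follow the descendants of each atom. Those papers separate two solutions by using the compactness of their supports, which is not available here. We use instead a supermartingale built from both solutions, in which their covariation cancels exactly.

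Section \ref{S:Prelim} contains the definition of a solution and some basic estimates. The results are stated in Section \ref{S:Main} and proved in Section \ref{S:Proofs}. Two technical lemmas and a compactness argument are deferred to the appendix.

\section{Some preliminaries}\label{S:Prelim}

Let $G(t,x)$ be the function whose Fourier transform in $x$ is $e^{-t|\xi|^\alpha}$, and let $G_t$ denote convolution with $G(t,\cdot)$. The symbol $\star$ stands for convolution in time and space, and $J_0(t,x):=G_t\mu(x)$. If $\alpha<2$, then $L$ is the generator with jump kernel $\nu(z)=c_\alpha|z|^{-1-\alpha}$, and (see \cite{BG})
\begin{equation}\label{E:Kernel}
t^{1/\alpha}G(t,x)\asymp\left(1\wedge\frac{t^{1/\alpha}}{|x|}\right)^{1+\alpha},
\end{equation}
where $\asymp$ means that the ratio lies between two positive constants. We write $\ip{\cdot,\cdot}$ for the pairing of a measure or a function with a function, $\|\cdot\|_p$ for the norm of $L^p(\R)$, and $[M]$ for the quadratic variation of $M$. The space of smooth functions that are bounded together with all their derivatives is $C_b^\infty$. Constants $c$ and $C$ may change from line to line.

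\begin{definition}\label{D:Sol}
Let $W$ be a space-time white noise with respect to a filtration $(\calF_t)$. An adapted, weakly continuous, $\calM_F(\R)$-valued process $(u_t,\,t\ge0)$ is a {\it solution} to \eqref{E:Heat} if:

(1) there is a predictable $u(t,x)\ge0$ such that a.s., $u_t(\ud x)=u(t,x)\ud x$ for almost all $t$;

(2) $\int_0^T\int_\R u(t,x)^{2\gamma}\ud x\ud t<\infty$ a.s., for all $T$;

(3) for all $\phi\in C_b^\infty$ and $t\ge0$, a.s.,
\begin{equation}\label{E:Weak}
\ip{u_t,\phi}=\ip{\mu,\phi}+\int_0^t\ip{u_s,L\phi}\ud s+\iint_{[0,t]\times\R}\phi(y)u(s,y)^\gamma\,W(\ud s,\ud y).
\end{equation}
\end{definition}

The stochastic integral is that of Walsh \cite{Walsh}. As usual, \eqref{E:Weak} extends to smooth time-dependent test functions, with $\partial_s+L$ in place of $L$. Solutions exist on a suitable probability space (see Lemma \ref{L:System} and its proof).

Since $\alpha>1$, the function $e^{-t}G(t,x)1_{\{t>0\}}$, whose Fourier transform is $(1+i\tau+|\xi|^\alpha)^{-1}$, belongs to the Sobolev space $H^{\delta_0}(\R^2)$ for some $\delta_0>0$. Let $\xi$ be a random signed measure on $[0,T]\times\R$ with total variation $|\xi|$, and let $\sigma$ be predictable. By Minkowski's inequality and It\^o's isometry,
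\begin{equation}\label{E:Sobolev}
\E\big\|G\star(\xi+\sigma\W)\big\|^2_{H^{\delta_0}(]0,T[\times\R)}\le C_T\left(\E|\xi|^2+\E\iint_{[0,T]\times\R}\sigma^2\right).
\end{equation}
We will combine this with the fact that for each $\epsilon>0$, there is $C_\epsilon$ such that
\begin{equation}\label{E:Young}
z^{2\gamma}\le\epsilon z^2+C_\epsilon z,\qquad\text{for all }z\ge0.
\end{equation}

\begin{lemma}\label{L:Basic}
Every solution satisfies $\E\iint_{[0,T]\times\R}(u+u^2)\le C$, where $C$ depends only on $\alpha$, $\gamma$, $T$ and $\mu(\R)$. The stochastic integrals in \eqref{E:Weak} are square integrable martingales, $\E\ip{u_t,\phi}=\ip{\mu,G_t\phi}$, and for almost all $(t,x)$,
\begin{equation}\label{E:Mild}
u(t,x)=J_0(t,x)+\big(G\star u^\gamma\W\big)(t,x),\qquad\text{a.s.}
\end{equation}
\end{lemma}

\begin{proof}
The total mass is a non-negative local martingale, so $\E\,u_t(\R)\le\mu(\R)$. Let $\tau_k$ be the time at which the integral in Definition \ref{D:Sol}(2) reaches $k$. The test functions $G_{t-s}\phi$ and the stochastic Fubini theorem show that $u=J_0+G\star(1_{[0,\tau_k]}u^\gamma\W)$ almost everywhere on $\{t\le\tau_k\}$. By \eqref{E:Sobolev},
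\[
\E\int_0^{T\wedge\tau_k}\!\!\int_\R u^2\le C_T\Big(\mu(\R)^2+\E\int_0^{T\wedge\tau_k}\!\!\int_\R u^{2\gamma}\Big)<\infty .
\]
Apply \eqref{E:Young} with $\epsilon=1/(2C_T)$ and let $k\to\infty$. This gives the first assertion, and the others follow from it.
\end{proof}

The exponent $a$ in \eqref{E:a} is the scaling exponent of the equation. Indeed, for $r>0$, $s\ge0$ and $x_0\in\R$, conditionally on the past up to time $s$, the field
\begin{equation}\label{E:Scaling}
(t,x)\longmapsto r^{-a}\,u(s+r^\alpha t,\,x_0+rx)
\end{equation}
is again a solution, with a rescaled noise and the rescaled $u_s$ as initial data. When using this fact, we work on the canonical space of $(u,W)$, where regular conditional probabilities exist.

Finally, define
\[
\Phi(z):=z^{2\gamma}\wedge z^{2\gamma-2}\quad(z>0),\qquad\Phi(0):=0 .
\]
This function is bounded by $1$ and tends to $0$ at both ends of $\R_+^*$.

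\section{Main results}\label{S:Main}

We say that the {\it contraction property} holds if any two solutions $u$ and $v$ with the same noise, and with initial data $\mu$ and $\mu'$ in $\calM_F(\R)$, satisfy
\begin{equation}\label{E:Contraction}
\E\left[(u_t-v_t)^+(\R)\right]\le(\mu-\mu')^+(\R),\qquad\text{for all }t\ge0.
\end{equation}
This implies the comparison principle and pathwise uniqueness.

\begin{theorem}\label{T:Stable}
Suppose that $\alpha\in\;]1,2[$ and $\gamma\in[\frac12,1[$.

{\em (1)} If $\gamma\ge\frac{\alpha+1}{2\alpha}$, then the contraction property holds. In particular, pathwise uniqueness holds for all $\mu\in\calM_F(\R)$.

{\em (2)} If $\gamma<\frac{\alpha+1}{2\alpha}$, then for every non-zero $\mu\in\calM_F(\R)$ and every sufficiently small $T>0$, there are two solutions $u$ and $v$ to \eqref{E:Heat}, with the same noise and with initial data $\mu$, such that $P(u_T\ne v_T)>0$.
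\end{theorem}

\begin{example}[Stable superprocesses]
Take $\gamma=\frac12$. Then $\gamma<\gamma_c(\alpha)$ for all $\alpha$. Hence for $1<\alpha<2$, the equation
\[
\partial_tu=-(-\Delta)^{\alpha/2}u+\sqrt u\;\W
\]
has non-negative solutions that are unique in law but not pathwise unique. This is so for $\mu=\delta_0$, and also when $\mu$ has a smooth, strictly positive, integrable density.
\end{example}

\begin{theorem}\label{T:Laplace}
Suppose that $\alpha=2$. There is $\gamma_0<\frac34$ such that for all $\gamma\in\;]\gamma_0,1[$, the contraction property holds. In particular, pathwise uniqueness holds for all $\mu\in\calM_F(\R)$.
\end{theorem}

The uniqueness statements are proved in Section \ref{SS:Unique}, and part (2) of Theorem \ref{T:Stable} in Section \ref{SS:Two}.

\begin{remark}
The argument of Yamada and Watanabe \cite{YW} cannot be applied directly to $u-v$, because white noise makes the It\^o correction of $\int(u-v)^+\ud x$ infinite. Moreover, by \cite{MMP1}, no argument that uses only the H\"older continuity of the coefficient can prove Theorem \ref{T:Laplace}. Theorem \ref{T:Stable} shows that non-negativity alone does not lower the threshold $\gamma_c(\alpha)$ either. For a fixed $\gamma\in\;]\gamma_0,\frac34]$, pathwise uniqueness holds for $\alpha=2$ and fails for every $\alpha\in\;]1,2[$.
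\end{remark}

The property of the Laplacian that is responsible for this difference is the following bound on small positive values of the solution.

\begin{proposition}\label{P:Tail}
Suppose that $\alpha=2$. There are universal constants $\kappa\in\;]0,\frac14]$ and $C$ such that for all $\gamma\in[\frac12,\frac34]$, every solution satisfies, for almost all $(t,x)$ and all $\theta>0$,
\begin{equation}\label{E:Tail}
\E\,\Phi\!\left(\frac{u(t,x)}\theta\right)\le C\left(1+\mu(\R)^{1/2}\,t^{-\frac{a+1}4}\right)\left(\frac{\theta^{1/a}}{\sqrt t}\right)^{\kappa}.
\end{equation}
\end{proposition}

This is proved in Section \ref{SS:Tail}. Summing over the levels $2^{-k}\theta$ gives a bound of the same form for $P(0<u(t,x)\le\theta)$. For $\gamma=\frac12$, sharper estimates were obtained in \cite{MMP2} from the log-Laplace equation, which is specific to that exponent.

\section{Proofs of the main results}\label{S:Proofs}

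\subsection{A criterion for uniqueness}\label{SS:Unique}

\begin{proposition}\label{P:Criterion}
Let $\alpha\in\;]1,2]$ and $\gamma\in[\frac12,1[$. Let $u$ and $v$ be solutions with the same noise and with initial data $\mu$ and $\mu'$. Suppose that for all $t,R>0$,
\begin{equation}\label{E:Criterion}
\lim_{\theta\downarrow0}\;\theta^{1-\alpha/a}\;\E\iint_{[0,t]\times[-R,R]}\Phi\left(\frac{u\vee v}{\theta}\right)=0 .
\end{equation}
Then \eqref{E:Contraction} holds.
\end{proposition}

We first deduce the uniqueness statements from Propositions \ref{P:Criterion} and \ref{P:Tail}.

\begin{proof}[Proof of Theorem \ref{T:Stable}(1) and Theorem \ref{T:Laplace}]
If $\gamma\ge\gamma_c(\alpha)$, then $1-\alpha/a\ge0$, and \eqref{E:Criterion} follows from dominated convergence. This proves Theorem \ref{T:Stable}(1), and Theorem \ref{T:Laplace} for $\gamma\ge\frac34$.

Now let $\alpha=2$ and $\gamma\le\frac34$, so that $a\le2$. The right-hand side of \eqref{E:Tail} is integrable near $t=0$, because $\frac{a+1}4+\frac\kappa2\le\frac78$. Since $\Phi((u\vee v)/\theta)\le\Phi(u/\theta)+\Phi(v/\theta)$, the expression in \eqref{E:Criterion} is at most $C\theta^{(a-2+\kappa)/a}$. It tends to $0$ if $a>2-\kappa$, that is, if
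\[
\gamma>\gamma_0:=1-\frac1{4-2\kappa}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{P:Criterion}}

Fix $\omega\in C_c^\infty(\R)$ with $0\le\omega\le1$. For $\theta,\lambda>0$, set $\epsilon=\theta/\lambda$ and $A=\lambda-L$. The kernel of $A^{-1}$ takes values in $[0,K]$, where
\[
K:=\int_0^\infty e^{-\lambda t}G(t,0)\,\ud t=c\,\lambda^{\frac1\alpha-1}.
\]
Hence $|h|_*^2:=\ip{h,A^{-1}h}\le K\|h\|_1^2$. For $z\in L^2(\R)$, define
\begin{equation}\label{E:F}
F(z):=\max\left\{\ip{z,\phi}-\frac\epsilon2\ip{\phi,A\phi}:\ \phi\in H^{\alpha/2}(\R),\ 0\le\phi\le\omega\right\}.
\end{equation}
This is the Moreau--Yosida regularization of $z\mapsto\ip{z^+,\omega}$ in the norm $|\cdot|_*$. Let $\phi$ be the maximizer. By Lemma \ref{L:Obstacle}, $f:=z-\epsilon A\phi$ belongs to $L^2(\R)$, and almost everywhere,
\begin{equation}\label{E:Contact}
\phi=\omega\ \text{ and }\ L\phi\le L\omega\ \text{ on }\{f>0\},\qquad
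\phi=0\ \text{ and }\ L\phi\ge0\ \text{ on }\{f<0\}.
\end{equation}
Set $Z:=\{x:\ |f(x)|\le\theta,\ \omega(x)>0\}$. The next lemma says that the second derivative of $F$ is carried by $Z$, and that on this set the heat flow dissipates $z^2/\epsilon$ as soon as $|z|$ is large compared with $\theta$.

\begin{lemma}\label{L:F}
For all $z,k\in L^2(\R)$,
\begin{equation}\label{E:Taylor}
F(z+k)\le F(z)+\ip{\phi,k}+\frac1{2\epsilon}|k1_Z|_*^2+\frac1\theta\int_\R k^21_{\{|k|>\theta\}},
\end{equation}
and
\begin{equation}\label{E:Dissip}
\ip{L\phi,z}\le\|L\omega\|_\infty\left(\|z^+\|_1+\epsilon\|L\omega\|_1\right)-\frac1\epsilon\int_Z\big((|z|-2\theta)^+\big)^2 .
\end{equation}
\end{lemma}

\begin{proof}
For all $z',f'\in L^2(\R)$, writing $z'=f'+(z'-f')$ in \eqref{E:F} gives
\[
F(z')\le\ip{(f')^+,\omega}+\frac1{2\epsilon}|z'-f'|_*^2 .
\]
By \eqref{E:Contact}, equality holds for $(z',f')=(z,f)$. Take $z'=z+k$ and $f'=f+k1_{Z^c}$. Since $z-f=\epsilon A\phi$, the second term increases by $\ip{\phi,k1_Z}+|k1_Z|_*^2/(2\epsilon)$. On $Z^c$, either $\omega=0$ or $|f|>\theta$, and in both cases $\phi=\omega1_{\{f>0\}}$. Therefore the first term increases by at most $\ip{\phi,k1_{Z^c}}+\int|k|1_{\{|k|>\theta\}}$. This proves \eqref{E:Taylor}.

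Next, $z=f+\theta\phi-\epsilon L\phi$ and $\ip{L\phi,\phi}\le0$, so by \eqref{E:Contact},
\[
\ip{L\phi,z}\le\ip{L\phi,f}-\epsilon\|L\phi\|_2^2\le\ip{L\omega,f^+}-\epsilon\|L\phi\|_2^2 .
\]
Again by \eqref{E:Contact}, $f^+\le z^++\epsilon|L\omega|$. On $Z$, we have $\epsilon|L\phi|\ge|z|-2\theta$. This proves \eqref{E:Dissip}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Criterion}]
Set $d=u-v$ and $D=u^\gamma-v^\gamma$. By Lemma \ref{L:Basic}, both belong to $L^2(\Omega\times[0,T]\times\R)$ for all $T$.

\medskip\noindent{\bf Step 1.} Fix $\delta>0$ and let $z_r=G_\delta d_r$. This is a square integrable continuous semimartingale with values in $L^2(\R)$. Let $\phi_r$ and $Z_r$ be associated with $z_r$ as above; they are $\calF_r$-measurable. For $h>0$, write $k=z_{r+h}-z_r=k_1+k_2$, where
\[
k_1=\int_r^{r+h}Lz_s\,\ud s,\qquad k_2(x)=\iint_{[r,r+h]\times\R}G(\delta,x-y)D(s,y)\,W(\ud s,\ud y).
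\]
We apply \eqref{E:Taylor} to $z_r$ and $k$, take expectations, divide by $h$, integrate over $r\in[0,t]$, and let $h\downarrow0$. The terms involving $F$ give $\E F(z_t)-F(z_0)$. The linear term gives $\E\int_0^t\ip{L\phi_r,z_r}\ud r$. In the two remaining terms, $k_1$ is negligible because $\E\|k_1\|_2^2=O(h^2)$.

For the quadratic term, notice that $|G(\delta,\cdot-y)1_{Z_r}|_*^2\le K\,(G_\delta1_{Z_r}(y))^2\le K\,G_\delta1_{Z_r}(y)$. By It\^o's isometry,
\[
\E|k_21_{Z_r}|_*^2\le K\;\E\int_r^{r+h}\!\ud s\int_{Z_r}G_\delta\big(D(s,\cdot)^2\big),
\]
and the time averages of $G_\delta(D^2)$ converge to $G_\delta(D^2)$ in $L^1(\Omega\times[0,t]\times\R)$.

The last term in \eqref{E:Taylor} disappears in the limit. Indeed, the function $e(s,x)=\int G(\delta,x-y)^2D(s,y)^2\ud y$ is integrable on $\Omega\times[0,T]\times\R$. Split $k_2(x)=k'(x)+k''(x)$ by restricting the stochastic integral to the times at which $e(s,x)\le N$ and $e(s,x)>N$, respectively. Then
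\begin{gather*}
k^21_{\{|k|>\theta\}}\le C\big(k_1^2+\theta^{-2}(k')^4+(k'')^2\big),\\
\E(k')^4\le CNh\;\E\int_r^{r+h}e\,\ud s,\qquad\E(k'')^2=\E\int_r^{r+h}e\,1_{\{e>N\}}\ud s .
\end{gather*}
The claim follows by letting $h\downarrow0$ and then $N\to\infty$.

We now use \eqref{E:Dissip}, together with $F(z_0)\le(\mu-\mu')^+(\R)$ and $\E\|z_r^+\|_1\le\mu(\R)$, to obtain
\begin{multline}\label{E:Ito}
\E F(z_t)\le(\mu-\mu')^+(\R)+t\|L\omega\|_\infty\big(\mu(\R)+\epsilon\|L\omega\|_1\big)\\
+\frac1\epsilon\,\E\iint_{[0,t]\times\{\omega>0\}}\left[\frac K2\,G_\delta(D^2)-\big((|G_\delta d|-2\theta)^+\big)^2\right]^+ .
\end{multline}
As $\delta\downarrow0$, the last expectation converges to the same expression without $G_\delta$.

\medskip\noindent{\bf Step 2.} Choose $\lambda$ so that $K=\frac12\theta^{2-2\gamma}$, that is, $\lambda=C\theta^{-\alpha/a}$. With $m=u\vee v$, we have $|d|\le m$ and $|D|\le|d|\,m^{\gamma-1}\le|d|^\gamma$. If $|d|\ge4\theta$, then $\frac K2D^2\le\frac14d^2\le(|d|-2\theta)^2$. If $|d|<4\theta$, then
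\[
\frac K2D^2\le\frac14\,\theta^{2-2\gamma}(m\wedge4\theta)^2m^{2\gamma-2}\le4\theta^2\,\Phi(m/\theta).
\]
Since $\theta^2/\epsilon=C\theta^{1-\alpha/a}$, hypothesis \eqref{E:Criterion} shows that the last term in \eqref{E:Ito} tends to $0$ when $\delta\downarrow0$ and then $\theta\downarrow0$.

For each smooth $\phi$ with $0\le\phi\le\omega$, we have $\epsilon\ip{\phi,A\phi}\to0$. The lower limit of $F(z_t)$, taken in the same order, is therefore at least $\sup_\phi\ip{d_t,\phi}=\ip{d_t^+,\omega}$. Since $F\ge0$, Fatou's lemma gives
\[
\E\ip{d_t^+,\omega}\le(\mu-\mu')^+(\R)+t\|L\omega\|_\infty\,\mu(\R).
\]
Finally, take $\omega$ equal to $1$ near the origin, replace it by $\omega(\cdot/R)$, and let $R\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{P:Tail}}\label{SS:Tail}

In this section, $\alpha=2$ and $\gamma\in[\frac12,\frac34]$, so $a\in[1,2]$. No constant depends on $\gamma$, on $\mu$ or on the solution. We examine the solution near a fixed point at successive scales. The first lemma will show that if the solution is not small at a given scale, then it has a fixed chance of staying away from zero. The second says that if it is small, then it becomes much smaller at the next scale.

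\begin{lemma}\label{L:Var}
Let $M_s=G_{1-s}u_s(0)$ for $s<1$. Then $M$ is a martingale, and $\mathrm{Var}(M_s)\le C(M_0+M_0^{3/2})$ for all $s<1$.
\end{lemma}

\begin{proof}
Set $f=J_0^2+G^2\star\E[u^{2\gamma}]$ on $]0,1]\times\R$. By Lemma \ref{L:Basic}, $M$ is a martingale, $\E M_s^2\le f(1,0)$, and $f=\E[u^2]$ almost everywhere, so $f$ is integrable. For all $h>0$, we have $u^{2\gamma}\le h^{2\gamma-2}u^2+h^{2\gamma-1}u$. By Lemma \ref{L:GG},
\[
f\le J_0^2+Ch^{2\gamma-1}J_0+h^{2\gamma-2}\,G^2\star f .
\]
We iterate this inequality, using Lemma \ref{L:GG} both for the successive terms and for the remainder. Since $2-2\gamma\ge\frac12$, there is a universal $h_0\ge1$ such that for $h\ge h_0$,
\[
f\le J_0^2+C\big(h^{2\gamma-2}J_0^2+h^{2\gamma-1}J_0\big).
\]
Evaluate at $(1,0)$, where $J_0=M_0$, and take $h=h_0\vee M_0$.
\end{proof}

\begin{lemma}\label{L:Small}
Let $X=G_1\mu(0)$, $Y=\langle\mu,e^{-|\cdot|}\rangle$ and $Y'=2^{a+1}\langle u_{3/4},e^{-2|\cdot|}\rangle$. Then $\E Y'\le C_0^2\,Y$ for some $C_0\ge1$. Moreover, there is $c_0\in\;]0,1]$ such that
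\[
\E\sqrt{Y'}\le\frac1{4C_0}\sqrt Y\qquad\text{whenever }X<c_0 .
\]
\end{lemma}

\begin{proof}
For $s\le1$ and $k=1,2$, we have $G_se^{-k|\cdot|}\asymp e^{-k|\cdot|}$. This gives the first assertion. For the second, assume that $Y>0$. Let $R$ be large and $\delta$ be small, and let $\chi$ be continuous with $1_{[-R,R]}\le\chi\le1_{[-2R,2R]}$. Set
\[
y_s=\ip{u_s,\chi},\qquad N_s=\big\langle u_s,G_{3/4-s}e^{-|\cdot|}\big\rangle,
\]
so that $N$ is a martingale and $N_0\le CY<Y/\delta$. Define
\[
\sigma=\inf\{s:\ y_s\le\delta Y\text{ or }N_s\ge Y/\delta\}\wedge\tfrac34,\qquad B=\{y_\sigma>\delta Y\}.
\]
Since $\E[Y'|\calF_\sigma]\le C(y_\sigma+e^{-R}N_\sigma)$, we have $\E[Y'1_{B^c}]\le C(\delta+e^{-R})Y$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{E:SqrtY}
\E\sqrt{Y'}\le C\sqrt Y\left((\delta+e^{-R})^{1/2}+P(B)^{1/2}\right).
\end{equation}

Suppose that $Y\le1$. Before time $\sigma$, H\"older's inequality gives
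\[
\frac{\ud[N]_s}{\ud s}\ge c_R\int_{-2R}^{2R}u(s,x)^{2\gamma}\ud x\ge c_R\,y_s^{2\gamma}\ge c_R\,(\delta Y)^{3/2}.
\]
On the other hand, $\E[N]_\sigma\le(Y/\delta)^2$. On $B$, either $N$ reaches $Y/\delta$ or $\sigma=\frac34$. Hence $P(B)\le C\delta+C_{R,\delta}\,Y^{1/2}$. We can thus choose $R$ and $\delta$, and then $Y_*\in\;]0,1]$, so that \eqref{E:SqrtY} gives the conclusion whenever $Y\le Y_*$.

If $Y>Y_*$ and $X<c_0$, then $y_0\le C_RX\le\delta Y$, provided $c_0$ is small enough. In this case $\sigma=0$ and $B$ is empty, so \eqref{E:SqrtY} again gives the conclusion.
\end{proof}

Lower bounds of this kind on the quadratic variation, which we use again in Section \ref{SS:Last}, are a feature of Krylov's proof \cite{Krylov} of the compact support property.

\begin{proof}[Proof of Proposition \ref{P:Tail}]
Fix $(t,x)$ such that \eqref{E:Mild} holds. Then $u(t,x)$ is the terminal value $M_t$ of the martingale $M_s=G_{t-s}u_s(x)$. Since $\Phi\le1$, we may assume that $\theta^{1/a}\le\sqrt t$. Set
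\[
r_j=2^{-j}\sqrt t,\quad t_j=t-r_j^2,\quad X_j=r_j^{-a}M_{t_j},\quad Y_j=r_j^{-a-1}\big\langle u_{t_j},e^{-|\cdot-x|/r_j}\big\rangle .
\]
Let $n\ge0$ be such that $\theta^{1/a}\le r_n<2\theta^{1/a}$, and let $U=r_n^{-a}u(t,x)$. Then
\begin{equation}\label{E:PhiU}
\Phi(u(t,x)/\theta)\le2\left(U^{1/2}\wedge U^{-1/2}\right).
\end{equation}
Call an index $j$ {\it large} if $X_j\ge c_0$, and let $S$ be the number of large indices $j<n$.

\medskip\noindent{\bf Few large indices.} By the scaling \eqref{E:Scaling} and Lemma \ref{L:Small}, applied successively at the times $t_j$,
\[
\E\left[\sqrt{Y_n}\;C_0^{-S}(4C_0)^{n-S}\right]\le\sqrt{Y_0}.
\]
On $\{S\le n/2\}$, the factor that multiplies $\sqrt{Y_n}$ is at least $2^n$. Also, $\E[\sqrt U\,|\calF_{t_n}]\le\sqrt{X_n}\le C\sqrt{Y_n}$. Therefore
\begin{equation}\label{E:Few}
\E\left[\sqrt U\,1_{\{S\le n/2\}}\right]\le C\,2^{-n}\sqrt{Y_0}\le C\,2^{-n}\mu(\R)^{1/2}\,t^{-\frac{a+1}4}.
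\end{equation}

\noindent{\bf Many large indices.} By scaling, Lemma \ref{L:Var} and Cantelli's inequality, there are $p\in\;]0,1[$ and $C_1\ge1$ such that for all $s\in[t_j,t]$,
\[
P\left(M_s\le\tfrac12M_{t_j}\,\middle|\,\calF_{t_j}\right)\le
\begin{cases}1-p,&\text{if }X_j\ge c_0,\\ C_1X_j^{-1/2},&\text{if }X_j\ge1.\end{cases}
\]
Let $\Lambda=16C_1^2$ and $g(z)=1\wedge(\Lambda/z)^{1/2}$. If $M_{t_{j+k}}>\frac12M_{t_j}$, then $X_{j+k}\ge2^{k-1}X_j$. Hence
\[
\E\left[g(X_{j+k})\,\middle|\,\calF_{t_j}\right]\le g(X_j)\times
\begin{cases}
\frac14+2^{(1-k)/2},&\text{if }X_j\ge\Lambda,\\
1-p+\left(2^{1-k}\Lambda/c_0\right)^{1/2},&\text{if }c_0\le X_j<\Lambda,\\
1,&\text{if }X_j<c_0 .
\end{cases}
\]
In the same way, $\E[g(U)|\calF_{t_j}]\le2g(X_j)$ for $j\le n$. Fix $k$ so that the first two factors are at most $1-p/2$.

Along each residue class of indices modulo $k$, the process $g(X_j)(1-p/2)^{-S_j}$ is then a supermartingale, where $S_j$ is the number of large indices less than $j$ in that class. If $S>n/2$, then in at least one class, the last index $j\le n$ satisfies $S_j\ge\frac n{2k}-1$. It follows that
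\begin{equation}\label{E:Many}
\E\left[g(U)1_{\{S>n/2\}}\right]\le2k\,(1-p/2)^{\frac n{2k}-1}.
\end{equation}
Since $U^{1/2}\wedge U^{-1/2}\le g(U)$ and $2^{-n}\le2\theta^{1/a}/\sqrt t$, the bounds \eqref{E:PhiU}--\eqref{E:Many} imply \eqref{E:Tail}.
\end{proof}

\subsection{Construction of two distinct solutions}\label{SS:Two}

For the rest of Section \ref{S:Proofs}, $\alpha<2$ and $\frac12\le\gamma<\gamma_c(\alpha)$, so that $a<\alpha$. Fix $q$ and $b$ with
\[
a+1<\alpha b<q<\alpha+1 .
\]
Because $(a+1)(2-2\gamma)=\alpha+1-2\gamma$, we can choose $\beta<1/\alpha$, close to $1/\alpha$, so that
\begin{equation}\label{E:Exponents}
b<\beta q\qquad\text{and}\qquad\eta:=b(2-2\gamma)+\beta(2\gamma-1)-1>0 .
\end{equation}

Say that a measure $\rho$ is {\it thin} at $x$ if $\int|y-x|^{-q}\rho(\ud y)\le1$. Such a measure gives mass at most $r^q$ to the interval of radius $r$ around $x$. For small $r$, this is much less than the mass $r^{a+1}$ singled out by the scaling \eqref{E:Scaling}.

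\begin{proposition}\label{P:Thin}
There are $T_0,\kappa_1,C>0$, depending only on $\alpha$, $\gamma$ and the above exponents, such that every solution $v$ with initial data $\mu$ satisfies, for $0<t\le T_0$ and $x\in\R$,
\[
P(v_t\text{ is not thin at }x)\le2\int_\R\big(t^{2/\alpha}+|y-x|^2\big)^{-q/2}\mu(\ud y)+C\,t^{\kappa_1}.
\]
\end{proposition}

For stable superprocesses, the related question of whether the density can vanish at a given point before extinction is studied in \cite{Hughes}.

We now define an approximation of \eqref{E:Heat} in which part of the mass that jumps into a fixed space-time box is delivered in atoms. Let $T\le1$, $\tau\le T/2$, $x_*\in\R$, and
\[
Q=[T-\tau,\,T-\tau/2]\times[x_*,\,x_*+\tau^\beta].
\]
Let $\psi(y)=(1+y^2)^{-2}$, and choose $c_1\in\;]0,1]$ so that
\begin{equation}\label{E:c1}
c_1\psi(y)\le\nu(x-y),\qquad\text{for all }y\in\R\text{ and }x\in[x_*,x_*+1].
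\end{equation}
This choice has no analogue for the Laplacian. Divide $Q$ into an $n\times n$ array of congruent rectangles, with lower left corners $(t_i,x_i)$, $1\le i\le n^2$. Let $W$ and $W_{ij}$, $0\le i<j\le n^2$, be independent white noises, and set $W_{ji}=-W_{ij}$. Consider the system
\begin{equation}\label{E:System}
\begin{aligned}
(\partial_t-L)v&=v^\gamma\W,\\
(\partial_t-L)w_i&=\xi_i+w_i\,u^{\gamma-1}\W+\sum_{j\ne i}\sqrt{w_iw_j}\;u^{\gamma-1}\W_{ij},\qquad u:=\sum_{j=0}^{n^2}w_j,
\end{aligned}
\end{equation}
for $0\le i\le n^2$, where the coefficients in the second line are $0$ when $u=0$. The initial data is $\mu$ for $v$ and $w_0$, and $0$ for the other components. The forcing terms are
\[
\xi_0=-c_1\,\ell(t)\,1_Q(t,x)\,\ud t\,\ud x,\qquad\xi_i=\epsilon_i\,\delta_{(t_i,x_i)}\quad(i\ge1),
\]
where
\[
\ell(t)=1\wedge\ip{w_0(t),\psi}^+,\qquad\epsilon_i=c_1\,n^{-2}|Q|\,\ell(t_i).
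\]
Thus for $i\ge1$, $w_i$ is the progeny of an atom of mass $\epsilon_i$ placed at $x_i$ at time $t_i$.

The noise terms have two useful properties. First, they add up to $u^\gamma\W$, so that
\begin{equation}\label{E:Sum}
(\partial_t-L)u=u^\gamma\W+\sum_i\xi_i .
\end{equation}
Second, the martingale measure that drives $w_i$ has intensity $w_iu^{2\gamma-1}$, which lies between $w_i^{2\gamma}$ and $u^{2\gamma}$. The following lemma is proved in the appendix.

\begin{lemma}\label{L:System}
{\em (1)} For each $n$, the system \eqref{E:System} has, on some filtered probability space, a solution with non-negative components, each of which belongs to $(L^1\cap L^2)(\Omega\times[0,t]\times\R)$ for all $t$.

{\em (2)} There is a non-decreasing function $\varpi$, depending only on $\alpha$, $\gamma$ and $\mu(\R)$, such that $\varpi(0+)=0$ and $\E|\ell(t)-\ell(s)|\le\varpi(|t-s|)$ for $s,t\le1$.

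{\em (3)} Write $u^n$ and $v^n$ for $u$ and $v$ in \eqref{E:System}. There are two solutions $\bar u$ and $\bar v$ to \eqref{E:Heat}, with the same noise and with initial data $\mu$, such that along a subsequence,
\[
\E\ip{u^n_T-v^n_T,\zeta}^+\longrightarrow\E\ip{\bar u_T-\bar v_T,\zeta}^+,\qquad\text{for all }\zeta\in C_c^\infty(\R).
\]
\end{lemma}

Fix $\zeta\in C_c^\infty(\R)$ with values in $[0,1]$, equal to $1$ for $|x-x_*|\le5\tau^\beta$ and to $0$ for $|x-x_*|\ge6\tau^\beta$. For $i\ge1$, define the events
\[
A_i=\{v_{t_i}\text{ is thin at }x_i\},\qquad B_i=\left\{\ip{v_T,\zeta}\le\tfrac12\ip{w_i(T),\zeta}\right\}.
\]
The main estimate says that if an atom is placed at a point where $v$ is thin, then $v$ usually fails to follow its progeny, although both are driven by $W$.

\begin{proposition}\label{P:Cluster}
There is $\tau_0>0$, depending only on $\alpha$, $\gamma$ and the above exponents, such that if $\tau\le\tau_0$, then for all $n$ and all $i\ge1$,
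\[
\E\big[\ip{w_i(T),\zeta}1_{B_i}\big]\ge\tfrac12\,\E\big[\epsilon_i1_{A_i}\big].
\]
\end{proposition}

Propositions \ref{P:Thin} and \ref{P:Cluster} are established in the next section. They yield the non-uniqueness as follows.

\begin{proof}[Proof of Theorem \ref{T:Stable}(2)]
Since $\mu\ne0$, we have $\ell(0)>0$. Let $T\le T_0\wedge1$ be so small that $\varpi(T)\le\ell(0)/4$ and $CT^{\kappa_1}\le\ell(0)/8$. By Proposition \ref{P:Thin} and dominated convergence, we can choose $x_*$ so large that for every solution $v$ with initial data $\mu$,
\[
P(v_t\text{ is not thin at }x)\le\ell(0)/4,\qquad\text{for }t\in[T/2,T],\ x\in[x_*,x_*+1].
\]
Set $\tau=\tau_0\wedge(T/2)$ and choose $c_1$ as in \eqref{E:c1}. None of these choices depends on $n$. By Lemma \ref{L:System}(2), $\E[\ell(t_i)1_{A_i}]\ge\ell(0)/2$ for all $i\geq 1$.

If at least one of the events $B_i$ occurs, then $\ip{v_T,\zeta}\le\frac12\sum_{i\ge1}\ip{w_i(T),\zeta}1_{B_i}$. Since $u\ge\sum_{i\ge1}w_i$, we have in all cases
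\[
\ip{u^n_T-v^n_T,\zeta}^+\ge\frac12\sum_{i\ge1}\ip{w_i(T),\zeta}1_{B_i}.
\]
By Proposition \ref{P:Cluster},
\[
\E\ip{u^n_T-v^n_T,\zeta}^+\ge\frac14\sum_{i\ge1}\E[\epsilon_i1_{A_i}]\ge\frac18\,c_1|Q|\,\ell(0)>0 .
\]
This bound does not depend on $n$, so Lemma \ref{L:System}(3) shows that $P(\bar u_T\ne\bar v_T)>0$.
\end{proof}

\subsection{Proofs of Propositions \ref{P:Thin} and \ref{P:Cluster}}\label{SS:Last}

\begin{proof}[Proof of Proposition \ref{P:Thin}]
We may take $x=0$ and $t\le1$. For $s>0$, let $V_s(y)=(s^{2/\alpha}+y^2)^{-q/2}$. Since $q>1$, we have $|LV_1(y)|\le C(1+|y|)^{-1-\alpha}$. By scaling, and because $0<1+\alpha-q<2$,
\begin{equation}\label{E:LV}
|LV_s(y)|+|\partial_sV_s(y)|\le\frac Cs\,V_s(y)\left(1\wedge\frac{s^{1/\alpha}}{|y|}\right)^{1+\alpha-q}.
\end{equation}
For $r<t$, write $s=t-r$ and set
\[
Y_r=\ip{v_r,V_s},\qquad y_r=\int_{|y|\le s^\beta}V_s(y)\,v_r(\ud y),\qquad e_r=\frac{\ud[Y]_r}{\ud r}=\int_\R V_s(y)^2\,v(r,y)^{2\gamma}\ud y .
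\]
By \eqref{E:LV}, the drift of $Y$ is bounded in absolute value by $Cs^{-1}(y_r+s^{\kappa_2}Y_r)$, where $\kappa_2=(\frac1\alpha-\beta)(1+\alpha-q)>0$.

For $|y|\le s^\beta$, we have $V_s(y)\ge cs^{-\beta q}$. H\"older's inequality and \eqref{E:Exponents} give
\[
e_r\ge c\,s^{-\beta q(2-2\gamma)}\int_{|y|\le s^\beta}(V_s\,v)^{2\gamma}\ge c\,s^{-\beta q(2-2\gamma)-\beta(2\gamma-1)}\,y_r^{2\gamma}\ge c\,s^{-1-\eta}\,y_r^{2\gamma}.
\]
Distinguishing the cases $y_r\le s^{\eta/2}$ and $y_r>s^{\eta/2}$, we find that $y_r/s\le s^{\eta/2-1}+Cs^{\eta/2}e_r$.

Let $\kappa_1=\kappa_2\wedge\frac\eta2$. As long as $Y\le1$, the drift of $2Y-Y^2$ is at most
\[
Cs^{\kappa_1-1}+\big(Cs^{\eta/2}-1\big)e_r\le Cs^{\kappa_1-1},
\]
provided $t\le T_0$ with $T_0$ small. Stopping when $Y$ reaches $1$, we obtain
\[
P(Y_r\ge1\text{ for some }r<t)\le2Y_0+Ct^{\kappa_1}.
\]
Outside this event, for each fixed $s'>0$, we have $\ip{v_r,V_{s'}}\le Y_r<1$ for $r$ close to $t$. Hence $\ip{v_t,V_{s'}}\le1$. Letting $s'\downarrow0$ shows that $v_t$ is thin at $0$.
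\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Cluster}]
Fix $i\ge1$ and $t_0\in\;]0,\tau]$. Translate space and time so that the atom is placed at the origin at time $t_0$. The time $T$ then becomes a time $\bar t\in[\tau/2,2\tau]$. Write
\[
w=w_i,\qquad\E'[\,\cdot\,]=\E[\,\cdot\;1_{A_i}],\qquad\bar\epsilon=\E'[\epsilon_i].
\]
Since $A_i$ and $\epsilon_i$ are known at time $t_0$,
\begin{equation}\label{E:Meanw}
\E'\ip{w_t,\phi}=\bar\epsilon\;G_{t-t_0}\phi(0),\qquad t\ge t_0 .
\end{equation}
Below, $t\in[t_0,\bar t\,]$, and $o(1)$ denotes a quantity that tends to $0$ with $\tau$, uniformly in all the other data.

\medskip\noindent{\bf Step 1: the localized mass.} Let $\phi$ be smooth with $1_{[-1,1]}\le\phi\le1_{[-2,2]}$, and set
\[
\phi_t(x)=\phi(x/t^\beta),\qquad m_t=\ip{w_t,\phi_t},\qquad\rho_t=w_t\big(\{|x|>t^\beta\}\big).
\]
Then $m_{t_0}=\epsilon_i$, and $m$ is the sum of a square integrable martingale and of a process with derivative $k_t=\ip{w_t,(\partial_t+L)\phi_t}$. By \eqref{E:Meanw} and \eqref{E:Kernel}, $\E'm_t\le\bar\epsilon$ and $\E'\rho_t\le C\bar\epsilon\,t^{1-\alpha\beta}$. Moreover, $|k_t|\le C(t^{-\alpha\beta}w_t(\R)+\rho_t/t)$. Since $\alpha\beta<1$,
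\begin{equation}\label{E:Errors}
\E'\int_{t_0}^{\bar t}\left(|k_t|+\frac{\rho_t}t+t^{\eta/3-1}m_t\right)\ud t\le o(1)\,\bar\epsilon .
\end{equation}
In particular, for every stopping time $\sigma$ with values in $[t_0,\bar t\,]$,
\begin{equation}\label{E:Step1}
\E'm_\sigma\ge(1-o(1))\,\bar\epsilon .
\end{equation}

\noindent{\bf Step 2: little mass is carried below the curve $t^b$.} Let $f(t,m)=t^bm/(t^b+m)$. With $z=m/t^b$,
\[
0\le\partial_mf\le1,\qquad\partial_tf=b\,t^{b-1}\frac{z^2}{(1+z)^2},\qquad\tfrac12\partial_m^2f=-\frac{t^{-b}}{(1+z)^3}.
\]
We claim that for small $\tau$, at the point $(t,m_t)$,
\begin{equation}\label{E:fDrift}
\partial_tf+\tfrac12\partial_m^2f\;\frac{\ud[m]_t}{\ud t}\le\frac{2b\,\rho_t}t+b\,t^{\eta/3-1}m_t .
\end{equation}
If $m_t\le2\rho_t$, this follows from $\partial_tf\le bm_t/t$. If $z\ge t^{-\eta/3}$, it follows from $\partial_tf\le bt^{b-1}$. In the remaining case, $w_t([-t^\beta,t^\beta])\ge m_t/2$, so by H\"older's inequality,
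\[
\frac{\ud[m]_t}{\ud t}\ge\int_{|x|\le t^\beta}w(t,x)^{2\gamma}\ud x\ge c\,t^{\beta(1-2\gamma)}m_t^{2\gamma}.
\]
By the definition of $\eta$, the ratio of the absolute value of the second term on the left of \eqref{E:fDrift} to the first is then at least
\[
c\,t^{-\eta}\,\frac{z^{2\gamma-2}}{1+z}\ge c\,t^{-\eta/3}.
\]
This exceeds $1$ for small $\tau$, which proves the claim.

Now $f(t_0,\cdot)\le t_0^b$, and $m\le2f(t,m)$ when $m\le t^b$. It\^o's formula, \eqref{E:fDrift} and \eqref{E:Errors} give, for every stopping time $\sigma$ as above,
\begin{equation}\label{E:Step2}
\E'\big[m_\sigma1_{\{m_\sigma\le\sigma^b\}}\big]\le2\,\E'f(\sigma,m_\sigma)\le2t_0^b+o(1)\,\bar\epsilon .
\end{equation}

\noindent{\bf Step 3: a superharmonic weight.} By \eqref{E:Exponents}, we can choose $p$ with $\frac b{\alpha\beta}<p<\frac q\alpha$. Let $s_0=2(2\tau)^{\alpha\beta}$ and
\[
\Psi_t(x)=\int_t^{s_0}s^{\frac1\alpha-p-1}\,G(2s-t,x)\,\ud s .
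\]
On $[t_0,\bar t\,]\times\R$, this function is smooth with bounded derivatives, and
\begin{equation}\label{E:Super}
(\partial_t+L)\Psi_t(x)=-t^{\frac1\alpha-p-1}G(t,x)\le0 .
\end{equation}
By \eqref{E:Kernel}, and since $q<1+\alpha$,
\begin{equation}\label{E:PsiUp}
\Psi_t(x)\le C|x|^{-q}\int_0^{s_0}s^{\frac q\alpha-p-1}\ud s\le o(1)\,|x|^{-q}.
\end{equation}
For $|x|\le14t^\beta$, keeping only $s\in[t^{\alpha\beta},2t^{\alpha\beta}]$ gives $\Psi_t(x)\ge ct^{-\alpha\beta p}$. Hence, for small $\tau$,
\begin{equation}\label{E:PsiLow}
t^b\,\Psi_t(x)\ge2,\qquad\text{for }|x|\le14t^\beta .
\end{equation}

\noindent{\bf Step 4: the mass of $v$.} Let $\chi$ be smooth, concave and non-decreasing on $\R_+$, with $0\le\chi(z)\le z$, and $\chi(z)=1$ for $z\ge2$. Set
\[
\Theta(t,x,m)=\chi\big(m\Psi_t(x)\big),\qquad H_t=\ip{v_t,\Theta(t,\cdot,m_t)},
\]
and
\[
\sigma=\inf\left\{t\ge t_0:\ m_t\le t^b\ \text{ or }\ H_t\ge m_t/2\right\}\wedge\bar t .
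\]
By the It\^o--Wentzell formula, $H$ is a local martingale plus a process with derivative
\begin{multline}\label{E:HDrift}
\ip{v_t,(\partial_t+L)\Theta}+\tfrac12\ip{v_t,\partial_m^2\Theta}\frac{\ud[m]_t}{\ud t}+\ip{v_t,\partial_m\Theta}k_t\\
+\int_\R\partial_m\Theta(t,x,m_t)\,\phi_t(x)\,\big(v^\gamma\,w\,u^{\gamma-1}\big)(t,x)\,\ud x .
\end{multline}
We examine these four terms for $t<\sigma$. By the concavity of $\chi$ and \eqref{E:Super},
\[
(\partial_t+L)\Theta\le\chi'(m\Psi)\,m\,(\partial_t+L)\Psi\le0,
\]
so the first term is non-positive. The second is non-positive by concavity. Since $z\chi'(z)\le\chi(z)$, we have $0\le\ip{v_t,\partial_m\Theta}\le H_t/m_t\le1$, so the third term is at most $|k_t|$.

The fourth term is the covariation of $v$ and $w$, and it vanishes. Indeed, $m_t\ge t^b$, so by \eqref{E:PsiLow}, $m_t\Psi_t\ge2$ on the support of $\phi_t$, and therefore $\partial_m\Theta=0$ there.

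On $A_i$, \eqref{E:PsiUp} gives $H_{t_0}\le\epsilon_i\ip{v_{t_0},\Psi_{t_0}}\le o(1)\,\epsilon_i$. Since $H\ge0$, localization, Fatou's lemma and \eqref{E:Errors} yield
\begin{equation}\label{E:Step4}
\E'\big[m_\sigma1_{\{H_\sigma\ge m_\sigma/2\}}\big]\le2\,\E'H_\sigma\le o(1)\,\bar\epsilon .
\end{equation}

\noindent{\bf Step 5: conclusion.} Let $B=\{m_\sigma>\sigma^b,\ H_\sigma<m_\sigma/2\}$. By \eqref{E:Step1}, \eqref{E:Step2} and \eqref{E:Step4},
\[
\E'[m_\sigma1_B]\ge(1-o(1))\,\bar\epsilon-2t_0^b .
\]
On $B$, we have $\sigma=\bar t$. The function $\zeta$ equals $1$ on the support of $\phi_{\bar t}$, so $m_{\bar t}\le\ip{w_{\bar t},\zeta}$. It vanishes for $|x|\ge7\tau^\beta$, and $7\tau^\beta\le14\,\bar t^{\,\beta}$, so \eqref{E:PsiLow} shows that $\ip{v_{\bar t},\zeta}\le H_{\bar t}$ on $B$. Thus $B\subset B_i$, and in the original coordinates,
\[
\E\big[\ip{w_i(T),\zeta}1_{B_i}\big]\ge(1-o(1))\,\bar\epsilon-2t_0^b .
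\]
The left-hand side does not depend on $t_0$. Letting $t_0\downarrow0$ completes the proof.
\end{proof}

\section{Appendix}

The first lemma is a standard regularity result for obstacle problems, in the spirit of \cite{BS}.

\begin{lemma}\label{L:Obstacle}
For $z\in L^2(\R)$, the maximizer $\phi$ in \eqref{E:F} exists, is unique and depends continuously on $z$. It belongs to $H^\alpha(\R)$, and $f=z-\epsilon A\phi$ satisfies \eqref{E:Contact}.
\end{lemma}

\begin{proof}
The maximizer is the projection of $(\epsilon A)^{-1}z$ on a closed convex set, for the inner product $\ip{\cdot,A\,\cdot}$. This gives the first assertion. It is also the weak limit in $H^{\alpha/2}$ of the solutions $\phi_n$ of the penalized equations
\[
\epsilon A\phi_n+f_n=z,\qquad f_n=n(\phi_n-\omega)^+-n\phi_n^- .
\]
Test this equation with $(\phi_n-\omega)^+$ and with $\phi_n^-$. Since $\ip{g^+,Ag}\ge0$ for all $g\in H^{\alpha/2}$, we get $\|f_n^+\|_2\le\|z-\epsilon A\omega\|_2$ and $\|f_n^-\|_2\le\|z\|_2$. Hence $f\in L^2$ and $\phi\in H^\alpha$.

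The optimality of $\phi$ means that $\ip{f,\phi'}\le\ip{f,\phi}$ for all admissible $\phi'$. By density, this holds for all measurable $\phi'$ with $0\le\phi'\le\omega$. Thus $\phi=\omega$ on $\{f>0\}$ and $\phi=0$ on $\{f<0\}$. Finally, if $g\in H^\alpha$ is non-negative, then $Lg=\lim_{t\downarrow0}(G_tg-g)/t\ge0$ almost everywhere on $\{g=0\}$. Apply this to $g=\omega-\phi$ and to $g=\phi$.
\end{proof}

The next estimates are of the kind used by Chen and Dalang \cite{CD1,CD3} to handle rough initial data.

\begin{lemma}\label{L:GG}
Let $\alpha=2$. There is a universal $C$ such that on $]0,1]\times\R$,
\[
G^2\star J_0\le CJ_0\qquad\text{and}\qquad G^2\star J_0^2\le CJ_0^2 .
\]
Moreover, the $n$-fold convolution $(G^2)^{\star n}$ tends to $0$ uniformly on this set as $n\to\infty$.
\end{lemma}

\begin{proof}
The first bound follows from $G(t,x)^2\le Ct^{-1/2}G(t,x)$ and the semigroup property. For the second, write $G(t-s,x-y)G(s,y-z)=G(t,x-z)\,\pi_z(s,y)$. Here $\pi_z(s,\cdot)$ is a Gaussian probability density bounded by $C\sqrt{t/(s(t-s))}$. Hence $\int_0^t\int\pi_{z_1}\pi_{z_2}\,\ud y\,\ud s\le C\sqrt t$, and we integrate against $G(t,x-z_1)G(t,x-z_2)\mu(\ud z_1)\mu(\ud z_2)$. Finally, by the Beta integral, $(G^2)^{\star n}(t,x)=c^n\,\Gamma(n/2)^{-1}\,t^{n/2-1}G(t/2,x)$.
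\end{proof}

\begin{proof}[Proof of Lemma \ref{L:System}]
We follow the usual scheme for constructing weak solutions (see \cite{Shiga}), in an $L^2$ setting.

\medskip\noindent{\bf Passage to the limit.} The following argument will be used twice. Consider a sequence of non-negative solutions to systems with a fixed number of components and of noises. Suppose that the noise coefficients are continuous, have uniformly linear growth and converge locally uniformly. Suppose also that the forcing terms have bounded total variation, and that the components and the noise coefficients evaluated along them are bounded in $L^1\cap L^2$ and in $L^2$ of $\Omega\times[0,t]\times\R$, respectively, for each $t$.

By \eqref{E:Sobolev} and Rellich's theorem, the components are tight in $L^2_{\rm loc}(\R_+\times\R)$. By Skorokhod's theorem, we may assume that along a subsequence they converge a.s.\ in this space, jointly with the noises. The limiting noises are independent white noises for the filtration generated by all the limits. The noise coefficients converge in $L^2_{\rm loc}$.

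Take a test function $\phi$ that either belongs to $C_c^\infty(\R)$ or equals $\psi$. Then the stochastic integrals and the terms containing $L\phi$ in the weak formulation converge in probability, locally uniformly in time. Indeed, $\phi$ and $L\phi$ vanish at infinity, so the contribution of large $|x|$ is uniformly small by the assumed bounds. The limits inherit these bounds by Fatou's lemma. This allows us to extend the weak formulation to $\phi\in C_b^\infty$ by using cut-off functions. The resulting right-hand sides define versions with values in $\calM_F(\R)$, which are weakly continuous except at the atoms of the forcing.

\medskip\noindent{\bf (1)} Extend the noise coefficients in \eqref{E:System} to all real arguments by taking positive parts. Each of them is continuous, is bounded by $(v^+)^\gamma$ or $(\sum_jw_j^+)^\gamma$, and vanishes when the component that it drives is non-positive. Replace each coefficient $\sigma$ by
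\[
\sigma_k(z)=\inf_{z'}\big(\sigma(z')+k|z-z'|\big).
\]
These functions are Lipschitz, satisfy $0\le\sigma_k\le\sigma$, and converge to $\sigma$ locally uniformly. The resulting system has a unique solution in $L^2(\Omega\times[0,t]\times\R)$, by Picard iteration between the successive times $t_i$.

This solution is non-negative. By stability of the Lipschitz system, it suffices to check this when the initial data and the atoms are smoothed in space, and each noise is projected on finitely many elements of an orthonormal basis of bounded functions. We can then apply It\^o's formula to $\|w_0^-\|_2^2$. The noise terms vanish, because the coefficients are zero where $w_0\le0$. Therefore
\begin{align*}
\frac12\frac{\ud}{\ud t}\|w_0^-\|_2^2&=-\ip{w_0^-,Lw_0}+c_1\,\ell(t)\ip{w_0^-,1_Q(t,\cdot)}\\
&\le\iint_{\R^2}w_0^-(x)\,w_0^+(y)\big(c_1\psi(y)1_Q(t,x)-\nu(x-y)\big)\,\ud x\,\ud y\le0,
\end{align*}
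by \eqref{E:c1}. The other components have non-negative forcing, and for them one only needs $\ip{g^-,Lg}\ge0$.

By the mild formulation, each component has mean mass at most $\mu(\R)+1$. Together with \eqref{E:Sobolev} and \eqref{E:Young}, this gives $L^2$ bounds that are uniform in $k$. We now pass to the limit $k\to\infty$. The functions $\ell$ converge locally uniformly, by the weak formulation for $\ip{w_0,\psi}$ and Gronwall's lemma, so the forcing terms converge as well. This proves (1). Applied to $v$ alone, the same argument gives a solution to \eqref{E:Heat} for all $\alpha\in\;]1,2]$ and $\gamma\in[\frac12,1[$.

\medskip\noindent{\bf (2)} The forcing in \eqref{E:Sum} has total variation at most $2$, and $\E\,u_t(\R)\le\mu(\R)+1$. By \eqref{E:Sobolev} and \eqref{E:Young}, $\E\iint_{[0,t]\times\R}u^2$ is bounded by a constant that depends only on $\alpha$, $\gamma$, $t$ and $\mu(\R)$. Hence for $s\le t\le1$ and all $\epsilon>0$,
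\[
\E|\ell(t)-\ell(s)|\le C(t-s)+\Big(\E\iint_{[s,t]\times\R}u^{2\gamma}\Big)^{1/2}\le C(t-s)+\big(C\epsilon+C_\epsilon(t-s)\big)^{1/2}.
\]
Taking the infimum over $\epsilon$ proves (2).

\medskip\noindent{\bf (3)} By (2), for each $\phi\in C_c^\infty(\R)$,
\[
\E\,\sup_t\Big|\sum_i\iint_{[0,t]\times\R}\phi\;\ud\xi_i\Big|\le C_\phi\left(\varpi(\tau/n)+1/n\right)\longrightarrow0 .
\]
We apply the passage to the limit to $(u^n,v^n,W)$, using \eqref{E:Sum} and the bounds obtained in the proof of (2). The limits $\bar u$ and $\bar v$ solve \eqref{E:Heat} with the same noise. The variables $\ip{u_T^n-v_T^n,\zeta}$ converge in probability and are bounded in $L^2(\Omega)$, so the expectations of their positive parts converge.
\end{proof}

\end{document}
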